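\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}

\begin{document}
\title[Complex structures on symplectic divisors and $4$-orbifolds]{On symplectic divisors and symplectic $4$-orbifolds which admit a complex structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a normal crossing configuration $D$ of symplectic surfaces in a closed symplectic $4$-manifold is symplectically isotopic to a complex curve, for a K\"ahler structure with the given symplectic form, whenever $2K+D$ has negative area. The inequality is sharp. We apply this to W.~Chen's problem on the existence of complex structures on symplectic $4$-orbifolds with vanishing canonical class and $b_1=0$. Every orbifold in his class is diffeomorphic to a cyclic quotient of a $K3$ surface with Du Val singularities, with the possible exception of three explicit families of index at most $5$. The same criterion extends the theorem of Liu and Ohta--Ono on symplectic $4$-manifolds with $K\cdot[\omega]<0$ to orbifolds.
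\end{abstract}
\maketitle

\section{Introduction and the main results}

This paper is about the existence of complex structures on symplectic $4$-orbifolds and, more generally, on symplectic $4$-manifolds together with a configuration of symplectic surfaces. The question was raised by Chen \cite{C} for a class of orbifolds with vanishing canonical class, and we start by recalling his setting.

Throughout, $(X,\omega)$ is a closed, connected, effective symplectic $4$-orbifold whose singular set is a disjoint union of embedded surfaces $\Sigma_i$, with isotropy of order $m_i>1$, and isolated points $q_j$, with isotropy groups $G_j\subset U(2)$. Let $m_j$ be the order of $\det(G_j)$, so that $q_j$ is a Du Val point exactly when $m_j=1$. We call $n=\operatorname{lcm}\{m_i,m_j\}$ the \emph{index} of $X$. The resolution $\pi:\tilde X\to |X|$ of \cite{C1} is a symplectic $4$-manifold. The preimage $D=\cup_kD_k$ of the singular set consists of a copy of each $\Sigma_i$ and the spheres of the minimal resolution of each $q_j$. One has
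\begin{equation}\label{crepant}
K_{\tilde X}+\sum_k\delta_kD_k=\pi^*K_X,\qquad 0\le\delta_k<1,
\end{equation}
where $\delta_k=1-1/m_i$ on the copy of $\Sigma_i$.

Suppose $K_X=0\in H^2(|X|;\Q)$ and $n>1$. Chen proved that $\tilde X$ is rational or ruled, and constructed a cyclic covering $Y\to X$ of degree $n$, the \emph{Calabi--Yau cover}, which has only Du Val points and trivial canonical bundle. When $b_1(X)=0$, the resolution $\tilde Y$ is a homology $K3$ surface, unless the singular set of $X$ consists of nine points of type $\frac13(1,1)$ or five points of type $\frac15(1,2)$ \cite[Theorems 1.1, 1.2]{C}. He asked whether $X$ admits a complex structure when $b_1(X)=0$, or equivalently whether $D\subset\tilde X$ can be made holomorphic \cite[Problem 1.3(2)]{C}.

Our main theorem is a general criterion for a configuration to be holomorphic. A \emph{symplectic divisor} is a finite union of embedded symplectic surfaces which meet transversely and positively, with no three through a point.

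\begin{theorem}\label{main}
Let $D$ be a symplectic divisor in a closed, connected symplectic $4$-manifold $(V,\omega)$ with canonical class $K$. If
$$(2K+D)\cdot[\omega]<0,$$
then $V$ has an $\omega$-compatible projective complex structure for which $D$ is isotopic, through symplectic divisors, to a complex curve.
\end{theorem}

Nothing is assumed about the genera, the self-intersections or the connectedness of $D$. The closest earlier results produce a deformation to a K\"ahler pair under stronger hypotheses. Li and Mak \cite{LM} treat the case $K+D=0$ with $D$ nonempty. Li and Ning \cite{LN} treat the case $(K+D)\cdot[\omega]<0$, with $D$ connected if $V$ is rational; see also \cite{LN1}. Many individual plane configurations were treated by Golla and Starkston \cite{GS}.

Theorem \ref{main} is sharp, as one sees from braided tori of the kind used in \cite{FS}. Let $\beta\subset S^1\times S^2$ be a closed pseudo-Anosov pure braid on four strands. Then $D=S^1\times\beta\subset T^2\times S^2$ is symplectic if the torus factor is large, and $2K+D=0$. Four disjoint holomorphic sections of a ruled surface have constant cross-ratio, so their complement is a product of a torus and a punctured sphere. The complement of $D$ is not of this form, since the center of its fundamental group is $\Z$.

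Next we turn to Chen's problem.

\begin{theorem}\label{cy}
Suppose $K_X=0$, $n>1$ and $b_1(X)=0$. Then $X$ is diffeomorphic, as an orbifold, to a projective orbifold with a Ricci-flat K\"ahler metric, and $Y$ is a $K3$ surface with Du Val points on which the deck group acts holomorphically, except possibly in the following cases:
\begin{itemize}
\item[(a)] $n=2$ or $4$, and $\delta_k\le\frac12$ for all $k$;
\item[(b)] the singular set consists of Du Val points and three points of type $\frac13(1,1)$;
\item[(c)] the singular set consists of nine points of type $\frac13(1,1)$, or of five points of type $\frac15(1,2)$.
\end{itemize}
In particular, the conclusion holds whenever $n\ge6$.
\end{theorem}

We do not decide the cases (a)--(c). Outside them, the other parts of \cite[Problem 1.3]{C}, on the singular set, its realization and the fundamental group, become questions about automorphisms of $K3$ surfaces. For isolated singularities, Jo and Park \cite{JP} recently proved that the orbifold Euler characteristic is nonnegative and that finitely many singularity types occur, and they asked whether $n\le19$. The answer is yes.

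\begin{corollary}\label{index}
If $K_X=0$ and $b_1(X)=0$, then $n\le66$. If $K_X=0$ and the singularities are isolated, then $n\le19$.
\end{corollary}

Finally, a symplectic $4$-manifold with $K\cdot[\omega]<0$ is rational or ruled, by Liu \cite{Liu} and Ohta--Ono \cite{OO}. The orbifold version is as follows.

\begin{theorem}\label{neg}
If $K_X\cdot[\omega]<0$, then there is an orbifold diffeomorphism from $X$ to a projective orbifold which preserves the canonical class and carries $[\omega]$ to an ample class. In particular, if $[\omega]=-K_X$, then $X$ is diffeomorphic to a log del Pezzo orbifold.
\end{theorem}

The proof of Theorem \ref{main} is by induction. Blowing down and removing spheres, much as in \cite{C,GS}, reduces it to a minimal pair. These steps can be reversed in the complex category, because the negativity of $2K+D$ makes the deformations of complex pairs unobstructed. In a minimal pair we find, with two exceptions, a ruling whose fibers meet $D$ at most four times. The complex structure then comes from the Riemann existence theorem, applied to the cross-ratio of the four points.

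Several ideas are borrowed. The use of $K+\frac12D$ is due to Palka \cite{Pa}, and the vanishing in Lemma \ref{vanish} was obtained for $\Q$-homology planes, by classification, by Pe{\l}ka \cite{Pe}. The search for a ruling of small degree follows the ``hunt'' of Keel and McKernan \cite{KM} and the notion of height of Palka and Pe{\l}ka \cite{PP}, although we use none of their classification results. The pseudoholomorphic cone theorem is due to Zhang \cite{Z}. Lemma \ref{ret} adapts an argument of Edmonds \cite{Ed}; compare Orevkov's treatment of trigonal curves \cite{Or}.

Section 2 derives the results on orbifolds from Theorem \ref{main}. Section 3 contains the constructions of complex structures. In Section 4 we analyze minimal pairs and finish the proof of Theorem \ref{main}.

\section{Proof of the theorems on orbifolds}

The construction of $\tilde X$ changes $\omega$ only in an arbitrarily small neighborhood of the singular set. Hence $\tilde X$ has symplectic forms $\tilde\omega$, with $D$ a symplectic divisor, whose classes are arbitrarily close to $\pi^*[\omega]$. Near $q_j$ one glues in a small multiple of a K\"ahler form on the minimal resolution of $\C^2/G_j$, and this form may be taken in any class positive on the exceptional curves. So the ratios of the areas of the spheres over the $q_j$ can be prescribed.

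\begin{lemma}\label{contract}
If $(2K_{\tilde X}+D)\cdot[\tilde\omega]<0$ for one of these forms, then $X$ is diffeomorphic to a projective orbifold, by a diffeomorphism preserving the canonical class.
\end{lemma}

\begin{proof}
By Theorem \ref{main} and isotopy extension, $D$ is a complex curve for a projective structure on $\tilde X$ with canonical class $K_{\tilde X}$. Quotient singularities are determined by their resolution graphs \cite{Br}. So the curves over the $q_j$ contract to singularities $\C^2/G_j$, and the resulting surface is projective \cite{Ar}. Give the copy of $\Sigma_i$ isotropy of order $m_i$. The identification with $X$ extends over $\Sigma_i$ by uniqueness of tubular neighborhoods. It extends over $q_j$ because every diffeomorphism of $S^3/G_j$ is isotopic to an isometry \cite{McC}.
\end{proof}

We write $[k_1,\dots,k_r]$ for a chain of spheres of squares $-k_1,\dots,-k_r$. The following standard computation will be used again in Section 4. Let $N=\cup N_i$ be a connected, negative definite configuration of embedded spheres with $N_i^2\le-2$, and let $B$ be a further curve, possibly empty. Define \emph{coefficients} $\nu_i$ by $(K+\frac12B+\sum_j\nu_jN_j)\cdot N_i=0$ for all $i$. Call $N_i$ \emph{marked} if $(K+B)\cdot N_i>0$.

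\begin{lemma}\label{graphs}
If all $\nu_i<\frac12$, then $N$ is of one of the following types.
\begin{itemize}
\item Du Val: an $ADE$ configuration of $(-2)$-spheres disjoint from $B$, with coefficients $0$.
\item $T_r$, $r\ge1$: a chain of $r$ $(-2)$-spheres, with $B\cdot N=B\cdot N_1=1$ for the first curve $N_1$, and with coefficients $\frac r{2r+2},\dots,\frac1{2r+2}$.
\item $U_k$, $k\ge0$: a chain $[3,2,\dots,2]$ of length $k+1$ disjoint from $B$, with coefficients $\frac{k+1}{2k+3},\dots,\frac1{2k+3}$.
\end{itemize}
If $B=\emptyset$ and $\max\nu_i=\frac12$, then all $\nu_i\in\{\frac14,\frac12\}$.
\end{lemma}

\begin{proof}
The inverse of the intersection matrix has negative entries, so nonzero coefficients decrease strictly on passing to a proper subconfiguration. Direct computation gives a coefficient $\ge\frac12$ for each of the following: one curve with $(K+B)\cdot N_i\ge2$; two marked curves joined by an unmarked chain; a marked curve meeting unmarked curves twice; and a chain which starts at a marked curve and forks into two unmarked curves at its other end. A configuration containing none of these is on the list. If $B=\emptyset$ and the maximum is $\frac12$, then $N$ is itself one of the four, namely $[4]$, $[3,2,\dots,2,3]$, $[2,3,2]$ or the fork. These have the stated coefficients.
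\end{proof}

In types $T_r$ and $U_k$ only the first curve is marked, and we call the rest of the chain its \emph{tail}.

\medskip
\noindent{\bf Proof of Theorem \ref{cy}:} By \eqref{crepant},
$$(2K_{\tilde X}+D)\cdot[\tilde\omega]=\sum_k(1-2\delta_k)\,\tilde\omega(D_k).$$
The copies of the $\Sigma_i$ contribute nonpositively. If some $\delta_k>\frac12$, the sum is negative once the other spheres over the $q_j$ are much smaller than $D_k$. Lemma \ref{contract} then makes $X$ a projective orbifold with $K_X=0$. It has a Ricci-flat K\"ahler metric by Yau's theorem, and $Y$ is its index one cover. Since $X$ is not as in (c), $\tilde Y$ is a complex $K3$ surface.

Now suppose that all $\delta_k\le\frac12$ and that $X$ is not as in (c), so that $\tilde Y$ is a homology $K3$ surface. Then all $m_i=2$. By Lemma \ref{graphs}, each $q_j$ either has $m_j\mid4$, or is of type $U_k$. In the second case it is the singularity $\frac1{2k+3}(2,-1)$, and $m_j=2k+3$. If $n$ has no odd prime factor we are in case (a).

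Otherwise let $q$ be an odd prime power dividing $n$, and let $g$ be a deck transformation of order $q$. By \cite[Theorem 1.1]{C}, $g$ has $s>0$ fixed points on $\tilde Y$, all lying over points of type $U_k$, and it has the same determinant at each of them. Replacing $g$ by a power, we may suppose that its rotation angles are $4\pi/q$ and $-2\pi/q$ at each fixed point. On $H^{2,+}(\tilde Y)=\R^3$ it acts as a rotation, by an angle $\theta\in\frac{2\pi}q\Z$. Adding the Lefschetz and $G$-signature formulas gives
$$s\Bigl(1+\cot\frac\pi q\cot\frac{2\pi}q\Bigr)=4+4\cos\theta,\quad\text{that is,}\quad s=\Bigl(2-2\cos\frac{2\pi}q\Bigr)(2+2\cos\theta).$$
In $\Q(\cos\frac{2\pi}q)$ the first factor generates the prime dividing $q$, which has ramification index $\varphi(q)/2$. The second factor is congruent to $4$ modulo this prime. As $s$ is an integer, $\varphi(q)=2$, so $q=3$.

The quotient $\tilde Y/\langle g\rangle$ has $b_2^+=1$ by \cite[Proposition 1.0]{C}. Hence $\theta\neq0$ and $s=3$. The three fixed points have stabilizers of order $3$ in the deck group, so they form orbits of size $n/3$, which is prime to $3$. Therefore $n=3$, and we are in case (b). \qed

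\medskip
\noindent{\bf Proof of Corollary \ref{index}:} We may assume $n\ge6$. If the singularities are isolated, then $b_1(X)=0$ by \cite[Theorem 1.2(1)]{C}. So Theorem \ref{cy} applies in both cases. A purely non-symplectic automorphism of a $K3$ surface has order at most $66$ \cite{Ni}. A projective surface with quotient singularities and torsion canonical divisor has index at most $19$ \cite[Proposition 6.1]{ETW}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{neg}:} Put $a=\pi^*[\omega]$. By \eqref{crepant},
$$(2K_{\tilde X}+D)\cdot a=2K_X\cdot[\omega]-\sum_i(1-2/m_i)\,\omega(\Sigma_i)<0.$$
So Lemma \ref{contract} applies. Choose the complex structure on $\tilde X$ as in Lemma \ref{general} below. By part (2) of that lemma $a$ is nef. By part (1), a curve orthogonal to $a$ and not contained in $D$ is an exceptional curve $E$.

The pullback of every class near $[\omega]$ is a limit of symplectic classes with the same canonical class, so it is nonnegative on $E$. Hence $E$ is orthogonal to $\pi^*H^2(|X|)$, that is, it is a combination of the spheres over the $q_j$. It meets these spheres nonnegatively, so the coefficients are nonpositive, which is absurd. Thus $a$ vanishes only on the contracted curves, and it descends to an ample class by the Nakai--Moishezon criterion. \qed

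\section{Constructing complex structures}

\subsection{Preliminaries}
We identify homology with cohomology and write $\omega$ for $[\omega]$ in products. A \emph{nodal divisor} is defined like a symplectic divisor, except that its components may have positive transverse double points. We call $(V,\omega,D)$ a \emph{negative pair} if $D$ is nodal and $(2K+D)\cdot\omega<0$. Then $V$ is rational or ruled \cite{Liu,OO}.

A \emph{deformation} is a path of symplectic forms and nodal divisors. By isotopy extension the divisor may be kept fixed. A negative pair is \emph{algebraic} if it deforms to a negative pair whose form tames an integrable complex structure $I$ for which $D$ is holomorphic. Such an $I$ is projective, because $b_2^+=1$.

Let $J$ be an $\omega$-tame almost complex structure making $D$ holomorphic. A \emph{curve} is an irreducible $J$-curve, and a class is \emph{effective} if it is a sum of curves. A class is \emph{nef} if it lies in the closed forward positive cone and is nonnegative on all curves. A class is \emph{exceptional} if it contains a symplectic $(-1)$-sphere. Besides positivity of intersections and the adjunction formula, we use the following standard facts.

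\begin{itemize}
\item[(J1)] Let $L$ be an integral class with $L^2-K\cdot L=2k\ge0$ and $(K-L)\cdot a<0$ for some nef class $a$. If $V$ is irrational, assume also that $L\cdot\omega>0$ and that $k$ exceeds a constant depending on $V$. Then $L$ has an effective representative through any $k$ points \cite{T,LL}.
\item[(J2)] Exceptional classes are invariant under deformation and effective for every $J$. Distinct ones intersect nonnegatively \cite{McD,LL}.
\item[(J3)] A \emph{fiber class} is a nef integral class $f$ with $f^2=0$ and $K\cdot f=-2$. It is the class of a ruling by $J$-spheres with finitely many reducible fibers, each of which blows down to a smooth fiber \cite{McD,Z1}.
\item[(J4)] For generic $J$, and along generic paths, every curve of negative square outside $D$ is an exceptional sphere, and these spheres together with $D$ have only nodes. For generic $J$, a smooth fiber of a ruling not contained in $D$ meets $D$ with multiplicity at most $2$ at each point. These are dimension counts; cf.\ \cite{MO}.
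\item[(J5)] Let $Z$ be a union of curves whose branches are smooth and pairwise transverse or simply tangent. After a small isotopy of $Z$, one can change $J$ near $Z$ to make it integrable there; cf.\ \cite{ST,MO}.
\end{itemize}

For generic $J$, an exceptional class $E$ which is nonnegative on the components of $D$ contains an exceptional curve. Indeed, some component $C$ of an effective representative has $E\cdot C<0$. It has negative square and is not in $D$, so it is exceptional, and $[C]=E$ by (J2).

By (J5) we may blow down exceptional curves as in complex geometry. Numerical statements about a blow-down can always be read in $V$, in the orthogonal complement of the contracted classes.

\subsection{Adding and removing spheres}

\begin{lemma}\label{vanish}
Let $G$ be a nodal curve on a smooth projective surface $V$. If $2K+G$ is not pseudoeffective, then $H^2(V,T_V(-\log G))=0$.
\end{lemma}

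\begin{proof}
Otherwise Serre duality gives a nonzero homomorphism $\phi:T_V(-\log G)\to K$. The source has determinant $-K-G$, so $\ker\phi$ is a line bundle of class $-2K-G+Z$ with $Z\ge0$. It therefore has positive degree on the general member of some very ample linear system. By the theorem of Miyaoka and Bogomolov--McQuillan \cite{BM}, a rank one foliation with this property is tangent to a pencil of rational curves.

Let $\mu:V'\to V$ resolve the base points, and let $F\subset V'$ be a general fiber. Then $\mu^*\phi$ is a logarithmic $1$-form with values in $\mu^*K$ which annihilates $TF$. Along $F$ it is a nonzero section of the trivial conormal bundle twisted by $\mu^*K$. This contradicts $\mu^*K\cdot F\le K_{V'}\cdot F=-2$.
\end{proof}

\begin{lemma}\label{general}
For an algebraic pair $(V,\omega,D)$, the complex structure $I$ can be chosen with the following properties.
\begin{itemize}
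\item[(1)] If $C\not\subset D$ is an $I$-curve with $C^2<0$, and $2K+D+C$ is not pseudoeffective, then $C$ is exceptional and $D+C$ is nodal.
\item[(2)] Let $a$ be a class in the open forward cone which is positive on the components of $D$ and on all exceptional classes, with $(2K+D)\cdot a<0$. Then $a$ is K\"ahler. In particular $[\omega]$ is K\"ahler.
\end{itemize}
\end{lemma}

\begin{proof}
For a reduced curve $G$, with components $G_i$ of geometric genus $g_i$, set
$$d(V,G)=10\chi(\mathcal O_V)-2K^2+\sum_i(g_i-1-K\cdot G_i).$$
If $G$ is nodal, this equals $-\chi(T_V(-\log G))$. Blowing up a point of multiplicity $m$ on $G$, and adding the exceptional curve to $G$, changes $d$ by $2-m$. So if $(V',G')$ is the minimal resolution of $G$ to a nodal curve, then $d(V',G')\le d(V,G)$, with equality only if $G$ is nodal.

By Lemma \ref{vanish} the locally trivial deformations of $(V,D)$ are unobstructed. Let $I$ be a very general small deformation. By the countability of the components of the relative Douady space and Sard's theorem, every $I$-curve $C$ follows all small deformations of $(V,I,D)$, keeping the singularity type of $G=D+C$. Hence the natural map
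$$H^1(T_{V'}(-\log G'))\to H^1(T_V(-\log D))$$
is onto, while the corresponding map on $H^0$ is injective.

If $2K+D+C$ is not pseudoeffective, neither is $2K_{V'}+G'$, and both groups $H^2$ vanish. Thus $d(V',G')\ge d(V,D)$. It follows that $g(C)-1-K\cdot C\ge0$, with equality only if $D+C$ is nodal. For $C^2<0$, adjunction now gives (1).

For (2), let $\omega_1$ be the form taming $I$. Its class is K\"ahler and satisfies the conditions imposed on $a$. If $a$ is not K\"ahler, let $b$ be the first non-K\"ahler class on the segment from $[\omega_1]$ to $a$. Then $b$ is nef with $b^2>0$, so by Nakai--Moishezon $b\cdot C=0$ for a curve $C$ with $C^2<0$. This curve is neither exceptional nor in $D$, and $(2K+D+C)\cdot b<0$. This contradicts (1).
\end{proof}

From now on we choose $I$ in this way, and let the deformation end at a K\"ahler form of class $[\omega]$.

\begin{lemma}\label{moves}
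Let $(V,\omega,D)$ be a negative pair.
\begin{itemize}
\item[(1)] Let $E$ be an exceptional sphere with $D+E$ nodal and $D\cdot E\le2$. Then the blow-down $(V',\omega',D')$ is a negative pair. If it is algebraic, so is $(V,\omega,D)$. The converse holds if $(2K+D+E)\cdot\omega<0$.
\item[(2)] Suppose a component $C$ of $D$ is an embedded sphere with $C^2\ge-1$. If $(V,\omega,D-C)$ is algebraic, so is $(V,\omega,D)$.
\end{itemize}
\end{lemma}

\begin{proof}
In (1), $2K+D$ is the pullback of $2K'+D'$ plus $(2-D\cdot E)E$, so the blow-down is negative. Deformations are compatible with blowing up a smooth point or a node of the divisor, or a point off it; see \cite[\S2]{LM}. One shrinks the ball, blows up along the deformation, and ends at a small K\"ahler blow-up. This gives the direct implication.

Next we prove (2) when $C^2=-1$. Let $I$ be the complex structure for $D-C$. An effective $I$-divisor of class $[C]$ has a component $C'$ with $C\cdot C'<0$. Then $C'$ has negative square, is not in $D-C$, and has area at most that of $C$. By Lemma \ref{general}, $C'$ is exceptional and $D-C+C'$ is nodal. By (J2), $[C']=[C]$.

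Join an almost complex structure making $D$ holomorphic to $I$ by a generic path $J_t$, tamed by the forms of the deformation and making $D-C$ holomorphic. By (J4) and the remark after it, $[C]$ contains an exceptional $J_t$-curve $C_t$ with $D-C+C_t$ nodal. It depends smoothly on $t$ by automatic transversality \cite{HLS}. This is the required deformation.

For the converse in (1), add $E$ to $D$ by what we have just proved, and blow it down along the deformation. Finally, if $C^2\ge0$ in (2), make $C^2+1$ small blow-ups at general points of $C$. Apply (1) to $D-C$, add the proper transform of $C$, and blow down again.
\end{proof}

\subsection{Rulings of degree at most four}
Let $J$ be generic and let $p:V\to S$ be a ruling with fiber class $f$. Its \emph{degree} is $d=D\cdot f$. Write $D^h$ for the union of the horizontal components of $D$. A fiber is \emph{special} if it is reducible, lies in $D$, or meets $D$ in fewer than $d$ points.

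By (J4) and (J5) we can make $J$ integrable near the special fibers. This creates no new ones, because reducible fibers, nodes and ramification points of $D^h\to S$ all count positively towards totals which are fixed by the topology. Near the special fibers, $p$ is now holomorphic for suitable coordinates on $S$.

Call an almost complex structure \emph{fibered} if it makes both $p$ and $D$ holomorphic, and let $\sigma$ be an area form on $S$. The forms $\omega+tp^*\sigma$, $t\ge0$, are a deformation, and for $d\le4$ they keep the pair negative. For large $t$ they tame any given fibered structure which agrees with $J$ on the fibers and near the special fibers.

\begin{lemma}\label{three}
A negative pair with a ruling of degree at most $3$ is algebraic.
\end{lemma}

\begin{proof}
Extend the coordinates above to a complex structure on $S$. Away from the special fibers, $V$ is a smooth bundle of Riemann spheres with structure group $PGL(2,\C)$. Every $(0,1)$-connection on it defines an integrable complex structure. That $D^h$ be holomorphic is an affine condition on the connection. It can be satisfied locally, since $PGL(2,\C)$ is triply transitive. A partition of unity gives an integrable fibered structure agreeing with $J$ on the fibers and near the special fibers.
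\end{proof}

For degree $4$ the complex structures on the fibers must be changed. Let $\Gamma=PSL(2,\Z)$ act on the upper half plane $\HH$, and let $j$ be the coordinate on $\HH/\Gamma$. Let $P\subset S^2$ be finite, and let $\tau_0$ be a smooth map from the universal cover of $S^2\setminus P$ to $\HH$. Assume that $\tau_0$ is equivariant for a homomorphism $\rho:\pi_1(S^2\setminus P)\to\Gamma$ and holomorphic near $P$. A point of $P$ is either a \emph{pole} of $j\circ\tau_0$, or has monodromy of finite order. We call it \emph{elliptic} if this order is $2$ or $3$.

\begin{lemma}\label{ret}
Suppose that there are at most two elliptic points, and that if there are two of the same order, then their monodromies are inverse up to conjugacy. Then there is a $\rho$-equivariant map $\tau_1$, equal to $\tau_0$ near the poles, which is holomorphic for some complex structure on $S^2$.
\end{lemma}

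\begin{proof}
We discard the points with trivial monodromy and use induction on $|P|$. If there are no poles, $\rho$ has finite cyclic image and $\tau_1$ can be constant. Otherwise we must find an orientation preserving branched covering $\tau_1$. Such a map induces a proper open map to $\HH/\operatorname{im}\rho$, so its image contains all of $\HH$, except possibly for the fixed points belonging to elliptic points of $P$.

Suppose first that a simple loop with trivial monodromy divides $P$ into two nonempty parts. Cap off both sides and apply induction. If both sides have poles, their maps take a common value at unramified points. Move these points into the caps by isotopies, and glue the two branched coverings crosswise along a slit.

If one side has no poles, it contains both elliptic points, with monodromies $\gamma^{\pm1}$ of order $m$. The map of the other side is then onto $\HH$, so it takes the fixed point of $\gamma$ as a value. Move a preimage into the cap. There the map has the form $w=z^k$, where $w$ linearizes $\gamma$. Replace it locally by $z^{k-1}(z-\epsilon)^{e/m}(z+\epsilon)^{1-e/m}$, with $0<e<m$ determined by $\gamma$.

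Now suppose there is no such loop. Let $\ell\subset\C\P^1$ be a circle through $j=\infty$ separating the two orbifold points, and make $j\circ\tau_0$ transverse to $\ell\setminus\{\infty\}$. A closed component of the preimage has trivial monodromy. It therefore bounds a disc disjoint from $P$, and can be removed by a homotopy.

What remains is a graph with the poles as vertices. Since $j\circ\tau_0$ preserves orientation near the poles, each edge maps to $\ell$ with degree one. After a further homotopy the map is a branched covering near the graph. Each component $R$ of the complement of a thin neighborhood of the graph is a planar surface. It maps to a disc about an orbifold point of order $m\in\{2,3\}$, and its boundary circles map by coverings of degrees $d_i>0$.

Let $w$ be a linearizing coordinate on $\HH$ over this disc. At the elliptic points in $R$, $w$ has the monodromy of $z^{e_k/m}$ with $0<e_k<m$. Then $\sum d_i\equiv\sum e_k\pmod m$, and $\sum e_k\le m$ by hypothesis. Hence $\sum d_i\ge\sum e_k$. Choose distinct points $x_i,y_k\in\C$ and a general polynomial $Q$ of degree $(\sum d_i-\sum e_k)/m$, and put
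$$w=Q(z)\prod_k(z-y_k)^{e_k/m}\prod_i(z-x_i)^{-d_i/m}.$$
For large $c$, the set $\{|w|\le c\}\subset\C\P^1$ is diffeomorphic to $R$, and $w$ has the required monodromy and boundary degrees. After rescaling we can match the boundary values of $w^m$. Fractional twists in the boundary collars then match those of $w$. Doing this for every $R$ gives $\tau_1$.
\end{proof}

Now let $V$ be rational and $d=4$, and assume:
\begin{itemize}
\item[(\dag)] no smooth fiber lies in $D$, and every exceptional curve $E$ in a fiber satisfies $E\not\subset D$ and $D\cdot E\ge3$.
\end{itemize}
Call a fiber \emph{elliptic} if it is one of the following chains, with $D^h$ meeting the $(-1)$-curve once:
\begin{itemize}
\item[(E2)] $[2,1,2]$, with $D^h$ also meeting both ends;
\item[(E3)] $[3,1,2,2]$, with $D^h$ also meeting one of the two ends;
\item[(E4)] $[4,1,2,2,2]$.
\end{itemize}

\begin{lemma}\label{four}
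Suppose a negative pair has a ruling of degree $4$ satisfying {\rm(\dag)}. If there are at most two elliptic fibers, and there are not two of type {\rm(E3)} with $D^h$ on the same end, then the pair is algebraic.
\end{lemma}

\begin{proof}
The Teichm\"uller space of the sphere with four marked points is $\HH$, and the mapping class group acts on it through $\Gamma$. So the fibers define a map $\tau_0$ as above, with $P$ the set of special values. By (J4) the irreducible special fibers give poles.

Let $F$ be a special fiber which does not give a pole. Its monodromy in the mapping class group has finite order $m\le4$. Over the $m$-fold cover of a small disc, the family extends to a product of a disc and $\C\P^1$ with four disjoint sections. The quotient of this product by $\Z_m$ is the relative log canonical model of the nodal pair $(V,D^h+F_{\rm red})$. Hence $V$ dominates the minimal resolution of the quotient.

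In fact $V$ equals this resolution near $F$. Otherwise the last curve blown up would meet the rest of $D^h+F_{\rm red}$ at most twice, contrary to (\dag). The monodromy is nontrivial in $\Gamma$ exactly when the rotation of $\C\P^1$ fixes two marked points and $m=2$, or when $m=3$ or $4$. These cases give the fibers (E2), (E3), (E4). The two kinds of (E3) have inverse monodromies of order $3$, and the other types have order $2$ in $\Gamma$. So Lemma \ref{ret} provides a holomorphic map $\tau_1$. After an isotopy, its complex structure on $S^2$ agrees with the given one near $P$.

As $\HH$ is contractible, $\tau_0$ and $\tau_1$ are joined by equivariant maps $\tau_t$ which are holomorphic near $P$ and equal to $\tau_0$ near the poles. Pull back the universal Teichm\"uller curve by $\tau_t$. Fill in the original fibers at the poles, and the resolved quotients at the other points of $P$. This gives a smooth family of pairs $(V_t,D_t)$ starting with $(V,D)$. They carry a path of fibered structures $J_t$, integrable near the special fibers, such that $J_0$ is tamed by $\omega+cp^*\sigma$ for large $c$ and $J_1$ is integrable.

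The class $[\omega]$ is positive on all components of fibers. So it is represented near each special fiber by a K\"ahler form, and near each other fiber by a closed form positive on the fibers. By the Thurston--Gompf construction \cite[Theorem 3.1]{Go}, each $J_t$ is tamed by a form of class $[\omega]+cf$ with $c$ large. Taming is an open and convex condition, so these forms can be chosen in a path.
\end{proof}

We call a ruling \emph{good} if it satisfies the hypotheses of Lemma \ref{three} or Lemma \ref{four}. To verify this in degree $4$, observe that the curves of square at most $-2$ in a fiber belong to $D$. Hence:
\begin{itemize}
\item a fiber (E2) contains two points where $D^h$ meets a vertical component of $D$;
\item a fiber (E3) contains one such point, and requires a horizontal component of degree at least $3$;
\item a fiber (E4) requires a vertical $(-4)$-sphere in $D$, and a horizontal component of degree $4$;
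\item if $D$ contains a section, every elliptic fiber contains a component of $D$ meeting that section.
\end{itemize}

\section{A reduction to rank one}

In this section we prove the following statement, and then deduce Theorem \ref{main}.

\begin{proposition}\label{alg}
Every negative pair is algebraic.
\end{proposition}

\subsection{The nef cone}
Let $J$ be generic. The next lemma holds on $V$ and, with the same proof, on its blow-downs. Note that curves orthogonal to a class of positive square are linearly independent, since they meet nonnegatively and lie in a negative definite subspace.

\begin{lemma}\label{cone}
{\rm(1)} A nef class $a$ with $a^2=0$ and $K\cdot a<0$ is a multiple of a fiber class.

{\rm(2)} Near a nef class $a$ with $a^2>0$, the nef cone is cut out by the curves orthogonal to $a$.

{\rm(3)} Suppose $\Theta$ is nonnegative on the nef cone and $K+\Theta$ is not. Then either $(K+\Theta)\cdot f<0$ for a fiber class $f$, or
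$$K+\Theta=-A+\sum z_iZ_i,\qquad z_i>0,$$
where $A$ is nef, $A^2>0$, and the $Z_i$ are curves forming a basis of $A^\perp$.
\end{lemma}

\begin{proof}
(1) Let $U$ be the smallest rational subspace containing $a$. By Kronecker's theorem there are integral classes $L=ta+\epsilon$ with $t$ arbitrarily large and $\epsilon\in U$ arbitrarily close to any given small vector. Then $L^2-K\cdot L=t(2a\cdot\epsilon-K\cdot a)+O(1)$ is large. So $L$ is effective by (J1), and $a\cdot\epsilon\ge0$. Hence $a\cdot U=0$. The radical of $U$ is thus a rational isotropic line containing $a$.

By (J1), a multiple of $a$ has a component $C$ through a point lying on no curve of negative square. Since $C\cdot a=0$, the class of $C$ is proportional to $a$. By adjunction it is a fiber class.

(2) Only curves of negative square impose conditions. Apart from components of $D$ they are exceptional. Since $a^\perp$ is negative definite, only finitely many of their walls come near $a$.

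(3) Let $t>0$ be minimal such that $\xi=K+\Theta+t\omega$ is nonnegative on the nef cone. Let $a$ span an extreme ray on which $\xi$ vanishes. Then $(K+\Theta)\cdot a<0$ and $K\cdot a<0$. If $a^2=0$, use (1). If $a^2>0$, then by (2) the curves $Z_i$ orthogonal to $a$ form a basis of $a^\perp$, and $\xi=\sum x_iZ_i$ with $x_i\ge0$. As $\omega\cdot Z_i>0$, we have $t\omega=A-\sum y_iZ_i$ with $y_i>0$ and $A$ a positive multiple of $a$. Take $z_i=x_i+y_i$.
\end{proof}

\subsection{The rank one model}
Apply Lemma \ref{cone}(3) with $\Theta=\frac12D$. The first alternative gives a ruling of degree at most $3$, and Lemma \ref{three} applies. So we may assume
\begin{equation}\label{dec}
K+\tfrac12D=-A+\sum z_iZ_i .
\end{equation}
Blow down exceptional curves among the $Z_i$ and their images as long as possible, obtaining $V\to W$. Write the image of $D$ as $B+N$, where $N=\cup N_i$ consists of the remaining $Z_i$. On $W$ we have
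$$K+\Delta=-A,\qquad \Delta=\tfrac12B+\sum\nu_iN_i,\qquad\nu_i<\tfrac12,$$
and $N$ has $b_2(W)-1$ components. Since $K\cdot N_i\ge0$ and $N$ is negative definite, $\nu_i\ge0$. Therefore $(K+N_i)\cdot N_i<(K+\Delta)\cdot N_i=0$, and the $N_i$ are embedded spheres with $N_i^2\le-2$.

In particular all the $Z_i$ are spheres. If $V$ were irrational, they would be orthogonal to the fiber class, which would then be proportional to $A$. This is impossible, so Proposition \ref{alg} is proved for irrational $V$.

For rational $V$ we use induction on the number of components of $D$, and then on $b_2(V)$. By Lemma \ref{moves} we may assume that the pair is \emph{minimal}: no component of $D$ is an embedded sphere of square $\ge-1$, and every exceptional curve $E$ has $D\cdot E\ge3$. Every ruling then satisfies (\dag), and it suffices to find a good one.

We shall also need $W$ for a decomposition \eqref{dec} satisfying a weaker condition:
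\begin{itemize}
\item[(\ddag)] $z_i\ge0$ for all $i$, with $z_i>0$ if $Z_i\subset D$, and exactly one component of $D$ is not among the $Z_i$.
\end{itemize}

\begin{lemma}\label{model}
Suppose that all $z_i>0$, or that {\rm(\ddag)} holds. Then on $W$:
\begin{itemize}
\item[(1)] each connected component of $N$ is Du Val or of type $T_r$ or $U_k$;
\item[(2)] every curve $C\not\subset N$ has $K\cdot C<0$;
\item[(3)] $B$ is empty, or irreducible of arithmetic genus $g\ge1$, and $V\to W$ is the minimal resolution to normal crossings of some double points of $B$ lying off $N$;
\item[(4)] every exceptional curve $E$ satisfies $\Delta\cdot E<1$ and $(B+N)\cdot E\ge3$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{graphs}. For a class $x$ on $W$, let $x^*$ be its orthogonal projection to $\R A$. Then $-K=-K^*+\sum\nu_i^0N_i$ with $\nu_i^0\ge0$, and $-K^*=A+\frac12B^*$ is a positive multiple of $A$. This gives (2).

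Let $y\in W$ be a point which is blown up in $V$. If $B+N$ were nodal at $y$, the last curve over $y$ would contradict minimality. So $y\notin N$, by (1), and $B$ is singular at $y$. In $\frac12D-\sum z_iZ_i$ the first curve over $y$ has coefficient $\frac12\operatorname{mult}_yB-1<\frac12$, so $y$ is a double point. By (J4) and minimality, $V$ is the minimal resolution over $y$.

If two different components of $B$ were tangent at $y$, the last curve over $y$ would have coefficient $0$, and so $z_i=0$ for it. This is excluded under either hypothesis. Hence a component of $B$ of arithmetic genus $0$ is an embedded sphere on $V$, of square $\ge-1$ by (2), contrary to minimality. So each component $B_i$ has arithmetic genus at least $1$, and $K+B_i$ is effective by (J1). Since $(2K+B)\cdot A=-2A^2<0$, there is at most one component. This proves (3).

For (4), we have $\Delta\cdot E=1-A\cdot E<1$. Thus $B\cdot E\le1$, so $E$ avoids the points $y$ and is an exceptional curve of $V$.
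\end{proof}

Marked curves have coefficient at least $\frac14$, and at least $\frac13$ unless their chain is $T_1$. For any exceptional curve $E$ on $W$,
\begin{equation}\label{noether}
\frac{(K^*\cdot E)^2}{(E^*)^2}=(K^*)^2=K^2+\sum_{N_i^2=-3}\nu_i,\qquad K^2=10-b_2(W).
\end{equation}
Rulings of $W$ will be pulled back to $V$. The curves contracted by $V\to W$ are then vertical, and those which lie in $D$ do not meet $D^h$.

We first dispose of the case $b_2(W)\le2$. If $b_2(W)=2$, then $W$ is ruled with $N$ as a section, and $\Delta\cdot f<2$ gives $B\cdot f\le3$. The ruling is good, as the section meets no vertical component of $D$.

If $W=\C\P^2$, then $\deg B\le5$. If $V\ne W$, project from a point $y$ which is blown up. The horizontal curves are $B$ and the first curve over $y$. The latter is a section meeting at most one other component of $D$, so the ruling is good. If $V=W$, make a small blow-up at a general point of $B$, or anywhere if $B=\emptyset$. This gives a good ruling without reducible fibers, and Lemma \ref{moves}(1) finishes the argument.

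From now on $b_2(W)\ge3$. Then $W$ contains an exceptional curve, by Lemma \ref{cone}(3) with $\Theta=0$. We need one more tool, a form of Nori's weak Lefschetz theorem \cite{No}. Let $N^0$ be the union of the Du Val components of $N$.

\begin{lemma}\label{nori}
Suppose $B\ne\emptyset$. If a connected union $Z\subset W\setminus N^0$ of closed surfaces supports a class of positive square, then $H_1(Z)\to H_1(W\setminus N^0)$ is onto.
\end{lemma}

\begin{proof}
The symplectic blow-down $(W,N)$ is a negative pair with fewer components than $D$, so it is algebraic by induction. On this complex surface $-K$ is big, by the formula in the proof of Lemma \ref{model}(2). Contract $N^0$. A nonzero cokernel, necessarily finite, would give a cover branched only at the Du Val points. This cover again has Du Val points and big $-K$, so it has $b_2^+=1$. But it contains at least two disjoint copies of $Z$.
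\end{proof}

\subsection{The case without marked curves}\label{goren}
Suppose that $N=N^0$ and that $B=\emptyset$ or $B=-K$. Then $K^2\ge1$, and every exceptional curve has $E\cdot N\ge2$.

If $K^2\ge3$, take an exceptional curve $E$. Then $(E^*)^2=1/K^2\le\frac13$, so the dominant weight with coordinates $E\cdot N_i$ has norm at most $\frac43$. Fundamental weights have norm at least $\frac12$, and less than $1$ only at the ends of a chain $A_r$. The sum of two end weights of one chain has norm at least $2$. So $E$ meets exactly two curves $N_1,N_2$, which are ends of different chains. Put $f=N_1+2E+N_2$.

If $K^2=2$, put $f=-K-\theta$, where $\theta$ is the highest root of a component of $N$. This class is nef, because $|\theta\cdot E|\le\sqrt3$ for exceptional $E$.

If $K^2=1$, then $-K-\theta$ is an exceptional curve for every such $\theta$. It meets $N$ twice in type $A$ and once otherwise. By Lemma \ref{model}(4), $B\neq\emptyset$ and all components have type $A$. If one of them is $A_r$ with $r\ge3$, let $\theta'$ be the highest root of the chain with its two ends removed, and put $f=(-K-\theta)+(-K-\theta')$. This class is nonnegative on $N$, and hence nef by (J2).

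In each case $f$ is a fiber class with $B\cdot f\le2$ and $N\cdot f\le2$. If the degree is $4$, the horizontal curves of $N$ lie in chains, so $D^h$ meets vertical components of $D$ in at most four points. There are then at most two elliptic fibers, both of type (E2), and the ruling is good.

It remains to consider $K^2=1$ when $N$ is a root system of rank $8$ in $E_8$ with components $A_1$ and $A_2$. Such a system is $8A_1$ or $4A_2$, and $H_1(W\setminus N)$ is $\Z_2^4$ or $\Z_3^2$ respectively. The first case contradicts Lemma \ref{nori} applied to $B$. We are left with
\begin{itemize}
\item[(I)] $K^2=1$, $B=-K$ and $N=4A_2$,
\end{itemize}
which we treat in Section \ref{last}.

\subsection{The case $B\neq\emptyset$}\label{bcase}
Put $L=K+B$. This class is effective. It has degree $1$ on marked curves and $0$ on the other curves of $N$, and $L\cdot B=2g-2\ge0$. A curve on which $L$ is negative is therefore exceptional and disjoint from $B$.

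\begin{lemma}\label{adjoint}
Either $L$ is nef, or $g=1$ and $L=E$ is an exceptional curve. In the latter case there are exactly three marked curves, $E$ meets each of them once, and $E$ meets no other curve of $N$.
\end{lemma}

\begin{proof}
Successively blow down exceptional curves disjoint from $B$. This gives $L=L'+G$, with $L'$ nef and $G$ the relative canonical divisor of the contraction. Let $E\subset G$ be an exceptional curve of $W$, with coefficient $c$ in $G$. It meets $N$ at least three times and the rest of $G$ at most twice. So it meets a curve $M\subset N$ outside $G$, and $1\ge L\cdot M\ge G\cdot M\ge c$. Thus $c=1$, which means that $E$ is a connected component of $G$.

Hence $G$ is a disjoint union of exceptional curves. Each curve $M\subset N$ meeting $G$ is marked, with $G\cdot M=1$ and $L'\cdot M=0$. Since $\Delta\cdot E<1$, each $E\subset G$ meets exactly three such curves $M_1,M_2,M_3$, and one of them, say $M_1$, is of type $T_1$. The class $6E+3M_1+2M_2+2M_3$ has positive square and is orthogonal to $L'$. By the Hodge index theorem $L'=0$, and $E$ is unique.
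\end{proof}

If $L$ is nef and $g=1$, then $L\cdot B=0$ and $B^2>0$, so $L=0$. This case was treated in Section \ref{goren}. There are three other cases.

\medskip
{\bf Case (1): $L=E$.} If two marked curves $M_1,M_2$ are of type $T_1$, take $f=M_1+2E+M_2$. The horizontal curves are $B$ and $M_3$, each of degree $2$. They meet vertical components of $D$ in at most three points, so the ruling is good.

Otherwise $M_1$ is of type $T_1$, and the other two coefficients are at least $\frac13$ and have sum less than $\frac34$. Let $s$ be the sum of the coefficients of the marked curves of type $U$, and let $u$ be twice the sum for type $T$. Then $-K^*\cdot E=1-s$ and $(E^*)^2=s+u-1$. So \eqref{noether} gives $K^2=(1-s-su)/(s+u-1)$. The possibilities for the chains of $M_2$ and $M_3$ are as follows.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
&T_2T_2&T_2T_3&T_2T_4&U_0T_2&U_0T_3&U_0T_4&U_1T_2&U_1U_0&U_0U_0\\ \hline
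K^2&\frac65&\frac{12}{11}&\frac{30}{29}&\frac59&\frac37&\frac7{19}&\frac4{17}&-\frac37&0
\end{array}$$
Only the last value is an integer. Blowing down $E$ then gives a surface with $K^2=1$ and $B=-K$, on which $M_2,M_3$ span a root system $A_2\subset E_8$. So $N^0$ spans a sublattice of finite index in $A_2^\perp=E_6$, and this index is the order of $H_1(W\setminus N^0)$. By Lemma \ref{nori}, applied to the tree $E\cup M_1\cup M_2\cup M_3$, the index is $1$. We are left with
\begin{itemize}
\item[(II)] $K^2=0$, $B=-K+E$, and $N$ consists of $M_1=[2]$, $M_2=[3]$, $M_3=[3]$ and $E_6$,
\end{itemize}
which we treat in Section \ref{last}.

\medskip
{\bf Case (2): $L$ is nef, $g\ge2$ and $L^2=0$.} By Lemma \ref{cone}(1), $L=(g-1)f$ for a fiber class $f$ with $B\cdot f=2$. The horizontal curves of $N$ are the marked ones, and they are sections. Their coefficients have sum less than $1$, because $\Delta\cdot f<2$. If there are at most two of them, the ruling is good, since a marked curve has at most one neighbor in $N$.

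Suppose there are three. The fibers consist of $(-2)$-curves and exceptional curves. Each exceptional curve in a fiber meets $B$ once, and so meets at most one marked curve. Each connected configuration of vertical $(-2)$-curves also meets at most one marked curve. A fiber with a single exceptional curve has just two components of multiplicity one, both $(-2)$-curves, so it cannot meet all three sections. Hence every reducible fiber is a chain $[1,2,\dots,2,1]$. Its two exceptional curves meet two of the sections, and its $(-2)$-curves form the tail of the third.

As $N$ has $b_2(W)-1$ components, there are exactly two reducible fibers. So two sections $M_2,M_3$ have nonempty tails. Their coefficients have sum less than $\frac34$, so one of them, say $M_2$, is of type $T_2$. Its tail is a single curve, with coefficient $\frac16$. In that fiber, the exceptional curve $E$ meeting $M_3$ has $\Delta\cdot E\ge\frac12+\frac16+\frac13=1$, a contradiction.

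\medskip
{\bf Case (3): $L$ is nef and $L^2>0$.} Successively blow down exceptional curves orthogonal to $L$, obtaining $W'$. There $K+L=2K+B$ is nonnegative on every curve of negative square, but not on the nef cone. In the second alternative of Lemma \ref{cone}(3) this forces $\sum z_iZ_i=0$. So either $W'=\C\P^2$, or there is a fiber class with $L\cdot f=1$.

In the latter case $b_2(W')=2$, since a reducible fiber would contain an exceptional curve orthogonal to $L$. Here $B\cdot f=3$. As $\Delta\cdot f<2$, at most one marked curve is horizontal, and it is a section. An unmarked horizontal curve $\sigma$ is orthogonal to $L$, so it is the negative section of $W'$, and it still has square $-2$ there. Then $L=\sigma+2f$, so no other curve of $N$ is horizontal. Moreover $\sigma$ meets no contracted curve, so its only possible neighbor in $N$ is one marked curve. In all cases the ruling is good.

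Suppose $W'=\C\P^2$. All the centers of $W\to W'$ lie on $B$, at smooth points. So over each center $y\in\C\P^2$ there is a chain $[2,\dots,2,1]$. Its exceptional curve $E$ meets $B$, and hence meets at most one marked curve. By Lemma \ref{model}(4), $E$ meets exactly one marked curve, and the first curve $N_y$ of the chain belongs to $N$. As marked curves have $L$-degree $1$, the curve $B$ is a quartic and the marked curves are lines.

Two marked lines meet at a center $y$. One of them is transverse to $B$ there, and so has a tail starting with $N_y$. Three marked lines cannot be concurrent, since two of them would meet $N_y$. They cannot form a triangle either. Each would then have a tail, so the sum $s$ of the marked coefficients would be at least $1$, whereas $A\cdot L=1-s>0$.

So there are at most two marked lines, and some center $y$ lies on all of them. Project from $y$. The horizontal curves are $B$, of degree $3$, and the section $N_y$. The neighbors of $N_y$ are at most one unmarked curve and at most one marked curve. If the marked one lies in a fiber (E3), then it is not of type $T$, for it would meet $D^h$ twice. It is then the $(-3)$-end of that fiber, whereas the unmarked neighbor can only be a $(-2)$-end. So the ruling is good.

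\subsection{The case $B=\emptyset$}
Now $W=V$ and $N=D$. By Section \ref{goren} we may assume that there is a marked curve. Let $N_1$ be the marked curve of a longest chain $U_k$. Put $p=2k+3$, so that $\nu_1=(p-1)/2p$.

Denote by $\bar x$ the projection of a class $x$ to the plane orthogonal to $N-N_1$. By Lemma \ref{cone}(2), the nef classes in this plane form a two-dimensional cone with $A$ on one edge. Let $a$ span the other edge. Then $a\cdot N_1>0$ and $K\cdot a<0$.

Suppose $a^2=0$, so that $a$ is a multiple of a fiber class $f$. Only $N_1$ is horizontal, and $\nu_1N_1\cdot f<2$. If $N_1\cdot f\le4$ the ruling is good, because $N_1$ has at most one neighbor and $D$ has no $(-4)$-sphere. Otherwise $N_1\cdot f=5$ and $k=0$.

In that case, counting ranks, a reducible fiber has a single component $E$ outside $N$. It is exceptional, of multiplicity at least $2$, and it is the only component meeting $N_1$. So it has multiplicity $5$ and meets $N_1$ once. It therefore meets two curves of the fiber. These are not both $(-2)$-curves, as the fiber would then be $[2,1,2]$. So one of them is an isolated $(-3)$-curve of $N$, which must have multiplicity $5/3$. This is absurd.

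Suppose $a^2>0$. Then $a$ is orthogonal to an exceptional curve $E$, and $E\cup(N-N_1)$ is negative definite. So $E$ meets $(-2)$-curves at most once. Since $\Delta\cdot E<1$, it meets marked curves at most twice. By minimality it meets one $(-2)$-curve $N_3$, and two marked curves counted with multiplicity. By negative definiteness one of these is $N_1$. Call the other $N_2$, allowing $N_2=N_1$.

If $N_3$ lies in a Du Val component, let $\xi$ be the projection of $K+\frac12D$, so that $\xi=-A+(\frac12-\nu_1)\bar N_1$. Then $\xi\cdot N_1<0$. Moreover $\xi\cdot E$ equals $0$ if $N_2=N_1$, and $\nu_2-\frac12<0$ otherwise. As $a$ is a positive combination of $\bar N_1$ and $\bar E$, we get $\xi=-ca+z\bar E$ with $c>0$ and $z\ge0$.

The difference $K+\frac12D-\xi$ is a positive combination of the curves of $N-N_1$, because the tail of $N_1$ now has the coefficients of type $T_k$. We have found a decomposition \eqref{dec} satisfying (\ddag), in which $B$ is the image of $N_1$. This case has already been treated.

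Finally suppose that $N_3$ lies in a marked chain, so that $\nu_3\ge1/p$. Then $N_2\neq N_1$, since $2\nu_1+1/p=1$. By negative definiteness, $N_3$ is adjacent neither to $N_2$ nor to a $(-2)$-curve. So its chain is $U_1$ and $\nu_3=\frac15$. From $\nu_1\ge\frac25$ and $\Delta\cdot E<1$ we get $\nu_2=\frac13$ and $p\le13$.

If $N_3$ is adjacent to $N_1$, then $p=5$, and the left side of \eqref{noether} is $\frac1{165}$. Otherwise it is
$$\frac{(15-p)^2}{30p(13p-15)}=\frac1{75},\ \frac8{1995},\ \frac1{765},\ \frac1{2640},\ \frac1{15015}\qquad\text{for } p=5,7,9,11,13.$$
The right side of \eqref{noether} is an integer plus a sum of fractions with odd denominators at most $p$. This excludes all the values but the last. For that one, $N$ must contain chains $U_0,U_1,U_2,U_4,U_5$, with $17$ curves in all. Then $(K^*)^2<9-17+\frac52<0$, a contradiction.

\subsection{The two remaining configurations}\label{last}
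In (I) and (II) we have $B^2=1$, and the pair $(W,N)$ is algebraic by induction. In (I), let $\theta_1,\dots,\theta_4$ be the highest roots, let $E_i$ be the exceptional curve of class $B-\theta_i$, and put $C_i=E_i+\theta_i$. In (II), let $\theta$ be the highest root of $E_6$, let $E_2$ be the exceptional curve of class $B-\theta$, and put
$$E_1=E,\qquad C_1=3E+M_1+M_2+M_3,\qquad C_2=E_2+\theta .$$
Each $C_i$ is an effective divisor of class $B$. Any two of the supports of $B$ and the $C_i$ meet transversely in one point.

\begin{lemma}\label{cycles}
Let $J'$ be a tame almost complex structure on $W$ for which $B$, $N$ and the $E_i$ are holomorphic. Then every effective representative of $[B]$ is an embedded torus or one of the $C_i$.
\end{lemma}

\begin{proof}
In (II), first blow down $E$. In both cases $B=-K$, and the curves orthogonal to $B$ are the eight given $(-2)$-curves, because these span $B^\perp$. A representative has the form $C+v$, where $B\cdot C=1$ and $v$ is a sum of these $(-2)$-curves. By adjunction $C^2=1+v^2\ge-1$, so $v$ is zero or a root. Since $C$ meets the $(-2)$-curves nonnegatively, a nonzero $v$ is a highest root. This gives the $C_i$.

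It remains to exclude a singular rational curve $C$ of class $B$. In (I), $H_1(C)$ is cyclic and cannot map onto $\Z_3^2$, contrary to Lemma \ref{nori}.

In (II), the curve $E_2$ meets $M_1$ and the curve $N'$ on the short arm of $E_6$. Consider the fiber class $f=M_1+2E_2+N'$ on $W$. The only horizontal curve of $N$ is the central curve of $E_6$, which is a section. The two long arms therefore lie in two further fibers. Counting ranks, each of these has one component outside $N$, of multiplicity at least $2$, and $C$ meets no other component of it. As $C\cdot f=3$, the curve $C$ is totally ramified over both fibers. It is also ramified over the first fiber, since $C\cdot E_2=1$. The total ramification is at least $5$, but a triple cover $S^2\to S^2$ has total ramification $4$.
\end{proof}

In particular $B$ is an embedded torus and $V=W$. Each $E_i$ has area less than that of $B$. So the pair $(V,N+E_i)$ is negative, and it is algebraic by Lemma \ref{moves}(2). Let $I_i$ be its complex structure, and $\omega^i_t$ the deformation, which ends in the class $[\omega]$.

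After pulling back by isotopies preserving $N\cup E_i$, we may assume that every $\omega_t^i$ tames $I_i$ along $N\cup E_i$. Indeed, once the nodes are made orthogonal, it suffices to carry an $I_i$-invariant normal bundle to the symplectic normal bundle. In the same way we arrange that, near each point where $C_i$ meets $B$ or another $C_j$, the structure $I_i$ is the standard one in a fixed Darboux chart having the two curves as axes. Hence there is an $\omega$-tame $J'$ which makes $D$ holomorphic, is integrable near $B$, and equals $I_i$ near $C_i$ for every $i$.

Let $\mathcal M$ be the component containing $B$ of the space of embedded $J'$-tori of class $[B]$. It is an oriented surface, by automatic transversality \cite{HLS}. Each member forms a symplectic divisor with $N$, because $B\cdot N\le1$.

We claim that $\mathcal M$ is not compact. Otherwise the universal curve $\mathcal U\to\mathcal M$ is a torus bundle over a closed surface. The evaluation map $e:\mathcal U\to V$ misses a component of $N$, so it has degree $0$. Every other member of $\mathcal M$ meets $B$ transversely in one point. These points form a section $\sigma$, which extends across $B$ because $J'$ is integrable there, and $e^*B=\pm[\text{fiber}]\pm\sigma$. The normal bundle of $\sigma$ is flat with structure group $SL(2,\Z)$, so $\sigma^2=0$. Then $(e^*B)^2=\pm2$, which contradicts $\deg e=0$.

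By Gromov compactness and Lemma \ref{cycles}, $\mathcal M$ contains tori $B'$ arbitrarily close to some $C_i$. Such a torus is $I_i$-holomorphic, and it is symplectic for all $\omega^i_t$. Moving $B$ to $B'$ in $\mathcal M$, and then following $\omega^i_t$, shows that $(V,\omega,D)$ is algebraic. This completes the proof of Proposition \ref{alg}.

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} After a symplectic isotopy, the components of $D$ meet orthogonally. By Proposition \ref{alg} and Lemma \ref{general}, $\omega$ is joined to a K\"ahler form $\omega'$ of the same class, for which $D$ is holomorphic, through symplectic forms nondegenerate on $D$. On a rational or ruled manifold, such a path can be replaced by a path of cohomologous forms nondegenerate on $D$, with the same endpoints \cite[Theorem 1.2.12]{MO}. Moser's theorem converts this path into an isotopy $\phi_t$ with $\phi_1^*\omega'=\omega$. The divisors $\phi_t^{-1}(D)$ and the pullback of the complex structure by $\phi_1$ are as required. \qed

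\end{document}
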